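\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calR}{\mathcal{R}}
\allowdisplaybreaks

\title{Inadmissibility of the Graybill--Deal estimator\\ and of two-step weighted least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the estimation of a coefficient vector shared by several Gaussian linear regressions with unknown and unequal error variances.
The standard procedure has two steps: it fits the regressions separately, and then pools them with weights computed from the residuals.
For a common mean this is the Graybill--Deal estimator, whose admissibility is a long-standing question.
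We prove that it is inadmissible under squared error loss, for any number of populations and all sample sizes, even among unbiased equivariant estimators.
More generally, two-step weighted least squares is admissible among unbiased estimators if and only if the row spaces of the designs are linearly independent, in which case the weights play no role.
The improved estimator adds a Hermite function of a single residual contrast.
It lowers the risk by at least a constant multiple of $\sigma_{\min}^4/\sigma_{\max}^2$, and for two samples of size at least six no unbiased estimator gains a larger order.

\medskip
\noindent\textbf{MSC:} Primary 62C15, 62F10; secondary 62J05.

\noindent\textbf{Keywords:} Admissibility, common mean, feasible generalized least squares, modified Cholesky decomposition.
\end{abstract}

\section{Introduction}\label{sec:intro}

Combining measurements of unequal and unknown precision is one of the oldest problems in statistics.
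As an example, suppose that $q$ laboratories measure the same quantity $\mu$, and that the $j$th one reports the mean $\bar y_j$ and the sample variance $s_j^2$ of $n_j$ normal observations.
With known variances one would weight each mean by its precision.
Substituting the sample variances gives
\begin{equation}\label{eq:GD}
\hat\mu_{\rm GD}=\frac{\sum_{j=1}^q n_j\bar y_j/s_j^2}{\sum_{j=1}^q n_j/s_j^2},
\end{equation}
which is known as the Graybill--Deal estimator \citep{GD59} and is the usual fixed-effect estimator in meta-analysis \citep{HKS08}.
The same recipe, applied to regressions that share their coefficients, gives two-step weighted least squares \citep{BW69}.
This paper asks whether these estimators can be improved simultaneously for all values of the parameters.

Much of the frequentist literature compares \eqref{eq:GD} with the individual sample means.
Graybill and Deal \citep{GD59} showed for $q=2$ that it improves on both when the samples are moderately large.
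Extensions and modified weights are given in \citep{BC74,KS74,NH77}.
When the order of the variances is known, \eqref{eq:GD} can be improved by using that information \citep{EP92}.
These results do not decide its admissibility on the unrestricted parameter space.

Bayesian arguments have given partial answers.
Zacks \citep{Z70} derived Bayes equivariant estimators of a common mean, and Kubokawa \citep{K87} constructed admissible minimax estimators, which differ from \eqref{eq:GD}.
The closest work to ours is that of Sinha and Mouqadem \citep{SM82} and of Duanmu, Roy and Schrittesser \citep{DRS21}.
For two samples, they proved that \eqref{eq:GD} is admissible within classes of weighted means whose weights depend on the sample variances alone.
As far as we know, admissibility among all estimators, or among all unbiased estimators, has remained open even for two samples of equal size; see \citep{PLCK07,DRS21} for accounts of the problem.

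We answer both questions in the negative, for every $q\ge2$ and all $n_j\ge2$ (Theorem~\ref{thm:GD}).
This is a special case of a result for arbitrary designs (Theorem~\ref{thm:main}), which leads to a necessary and sufficient condition for two-step weighted least squares to be admissible among unbiased estimators (Theorem~\ref{thm:iff}).
The improvement is not a Stein effect: the coefficient may be scalar, and the improved estimator is unbiased.

Our construction bears some resemblance to the two-step approach of Cao and Lee \citep{CL25} to multivariate regression.
They fit the responses one at a time, regard the residuals as a new sample that carries information on the error precision, and use the modified Cholesky decomposition (MCD) to turn dependence among the errors into regressions.
We work with a residual that the weights in \eqref{eq:GD} ignore, namely the discrepancy between the separate fits.
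Regressing the errors on this residual reduces the first-order change in risk to an expression in independent chi-square variables.
The residual then serves as one more observation on the error variance.

Several ingredients have precedents.
For a common mean, regression on the difference of the sample means and weights that involve this difference are classical \citep{Z70,BC74}.
The use of a mean to improve inference on a variance goes back to Stein \citep{S64}, and perturbation arguments for inadmissibility are developed in \citep{B79}.
We also use the normal and chi-square integration by parts identities \citep{S81,EM76}.
What is new is the form of the correction and a risk bound that is uniform in the variance ratios.

Section~\ref{sec:prelim} describes the model and the two-step estimator.
Section~\ref{sec:method} constructs the improved estimator, and Section~\ref{sec:theory} states its properties.
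Section~\ref{sec:disc} discusses limitations and open questions.
All proofs are in the supplementary material at the end of the paper.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear regressions with a common coefficient vector}

We observe independent vectors
\begin{equation}\label{eq:model}
y_j=X_j\beta+\epsilon_j,\qquad \epsilon_j\sim N_{n_j}(0,\sigma_j^2I_{n_j}),\qquad j=1,\dots,q,
\end{equation}
where the matrices $X_j\in\bbR^{n_j\times p}$ are known, and $\beta\in\bbR^p$ and $\sigma_1^2,\dots,\sigma_q^2>0$ are unknown.
Let $p_j={\rm rank}(X_j)$ and $m_j=n_j-p_j$.
We write $\sigma_{\min}$ and $\sigma_{\max}$ for the smallest and largest $\sigma_j$, $A^+$ for the Moore--Penrose inverse of a matrix $A$, and $\|\cdot\|$ for the Euclidean or operator norm.
Two conditions will be used.
\begin{itemize}
\item[(A1)] (identifiability) The matrix $\sum_jX_j^TX_j$ is nonsingular, and $m_j\ge1$ for all $j$.
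\item[(A2)] (overlap) $\sum_jp_j>p$.
\end{itemize}
Condition (A1) is what is needed to define the two-step estimator.
Under (A1), condition (A2) says that the row spaces of $X_1,\dots,X_q$ are linearly dependent.
It holds, for instance, if some nonzero linear function of $\beta$ is estimable from two different responses.
The common mean model has $p=1$ and $X_j=(1,\dots,1)^T$, and satisfies both conditions when $q\ge2$ and all $n_j\ge2$.

\begin{remark}
Model \eqref{eq:model} covers correlated responses with a known Cholesky factor.
Let the $j$th column of $Y\in\bbR^{n\times q}$ have mean $X_j\beta$, and let the rows of $Y$ be independent and Gaussian with precision matrix $LD^{-1}L^T$.
Here $L$ is a known unit lower triangular matrix and $D$ is an unknown diagonal matrix.
Then the columns of $YL$ follow \eqref{eq:model} with designs $\sum_lL_{lj}X_l$.
\end{remark}

\subsection{Two-step estimator and admissibility}

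Fix constants $c_1,\dots,c_q>0$.
The separate fits and the variance estimates are
\[
\hat b_j=(X_j^TX_j)^+X_j^Ty_j,\qquad s_j^2=\|y_j-X_j\hat b_j\|^2/c_j .
\]
The variables $G_j=s_j^2/\sigma_j^2\sim\chi^2_{m_j}/c_j$ are independent of each other and of the vectors $X_l^T\epsilon_l$.
The two-step estimator is
\begin{equation}\label{eq:twostep}
\hat\beta=M^{-1}\sum_{j=1}^q\frac{X_j^Ty_j}{s_j^2},\qquad M=\sum_{j=1}^q\frac{X_j^TX_j}{s_j^2}.
\end{equation}
The choice $c_j=m_j$ gives \eqref{eq:GD} in the common mean model.
We allow arbitrary $c_j$ so as to include the divisor $n_j$ and other degrees-of-freedom corrections.

For a fixed positive definite matrix $Q$, the risk of an estimator $\delta$ is
\[
\calR(\delta)=\bbE\{(\delta-\beta)^TQ(\delta-\beta)\}.
\]
An estimator is admissible in a class if no member of the class has a risk that is never larger and is smaller somewhere.
We call $\delta$ equivariant if replacing every $y_j$ by $ty_j+X_j\beta_0$, with $t\ne0$ and $\beta_0\in\bbR^p$, changes $\delta$ into $t\delta+\beta_0$.

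\section{An improved two-step estimator}\label{sec:method}

Throughout this section we assume (A1) and (A2).
We first extract a residual from the separate fits and then use it to correct \eqref{eq:twostep}.

\subsection{First step: a residual contrast}

Choose a smallest set of responses whose row spaces are linearly dependent, and label them $1,\dots,r$, where $r\ge2$.
Pick $u_j$ in the row space of $X_j$, not all zero, with $u_1+\dots+u_r=0$.
By minimality, any $r-1$ of these vectors are linearly independent.
Hence $U=(u_1,\dots,u_r)\in\bbR^{p\times r}$ satisfies
\begin{equation}\label{eq:U}
U^T(U^T)^+f=f\qquad\text{for all } f\in\bbR^r \text{ with } f_1+\dots+f_r=0 .
\end{equation}
Put $v_j=u_j^T(X_j^TX_j)^+u_j>0$ for $j\le r$.
For $j>r$, put $u_j=0$ and fix any $v_j>0$.
Define
\[
\tau_j=v_j\sigma_j^2,\qquad S_j=v_js_j^2=\tau_jG_j,\qquad
\tau=\sum_{j=1}^r\tau_j,\qquad T=\sum_{j=1}^rS_j,\qquad Z=\sum_{j=1}^ru_j^T\hat b_j .
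\]
Then $Z\sim N(0,\tau)$, independently of $S_1,\dots,S_q$.

Since ${\rm Cov}(X_j^T\epsilon_j,Z)=\sigma_j^2u_j$, the first regression in a Cholesky decomposition that starts from $Z$ reads
\begin{equation}\label{eq:chol}
X_j^T\epsilon_j=\frac{\sigma_j^2u_j}{\tau}\,Z+\xi_j,\qquad j=1,\dots,q.
\end{equation}
The innovations $\xi_j$ have mean zero and are independent of $(Z,S_1,\dots,S_q)$.
They are therefore uncorrelated with any correction built from these variables.

\subsection{Second step: correcting the estimator}

Fix an integer $\ell$ and constants $a$ and $h$ with
\begin{equation}\label{eq:tuning}
\ell\ge2\max_{i,j\le r}\frac{(m_i+2)c_j}{c_i},\qquad a=\ell+\frac12,\qquad h=\frac{\min(1,c_1,\dots,c_r)}{2\ell+3}.
\end{equation}
Let $\psi$ be the odd Hermite function
\[
\psi(x)=(-1)^{\ell+1}\frac{d^{2\ell+1}}{dx^{2\ell+1}}\,e^{-x^2/2}.
\]
Write $e_1,\dots,e_r$ for the standard basis of $\bbR^r$, and let $\mathbf 1=e_1+\dots+e_r$.
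We define the random vectors
\begin{align}
f^{(0)}&=\frac{1}{T^{\ell+1}}\,\psi\Big(\frac{Z}{\sqrt{hT}}\Big)\sum_{j=1}^rS_j^{\,a}\,(re_j-\mathbf 1),\label{eq:f0}\\
f^{(j)}&=\frac ZT\,e^{-Z^2/(2T)}\,I(S_j>T/2)\,(\mathbf 1-re_j),\qquad j=1,\dots,r.\label{eq:fj}
\end{align}
The coordinates of each of them sum to zero.
Let $\calJ=\{j\le r:m_j=1\}$.
For constants $\theta,\eta>0$, the proposed estimator is
\begin{equation}\label{eq:new}
\tilde\beta=\hat\beta+\eta\,w\,Q^{-1}M(U^T)^+f,\qquad
f=f^{(0)}+\theta\sum_{j\in\calJ}f^{(j)},\qquad
w=\Big(\sum_{j=1}^q\frac1{S_j}\Big)^{-2}.
\end{equation}

\begin{remark}
The motivation for \eqref{eq:f0} is as follows.
If $\tau$ were known, a large value of $(S_j/\tau)^a$ would indicate that $\sigma_j^2$ has been overestimated, so that the $j$th response deserves more weight.
The only information on $\tau$ beyond $T$ is the single variable $Z$, whose high negative powers are not integrable.
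The Hermite function is a bounded substitute for such a power: by Lemma~\ref{lem:id}, averaging over $Z$ produces a negative power of $\tau+hT$.
The factor $w$ keeps the correction small when some $S_j$ is small.
The terms \eqref{eq:fj} are needed only when a variance is estimated with one degree of freedom, where they offset a logarithmic factor in the second moment of the correction.
\end{remark}

\section{Theoretical properties}\label{sec:theory}

We give two kinds of results: (1) domination of the two-step estimator, including the Graybill--Deal estimator, and (2) sharpness of the condition and of the order of the gain.

\subsection{Domination of the two-step estimator}

Our main theorem shows that a small enough correction lowers the risk at every parameter value.

\begin{theorem}[Domination of two-step weighted least squares]\label{thm:main}
Assume (A1) and (A2).
There are constants $\theta,\eta_0,\kappa>0$, not depending on $(\beta,\sigma_1^2,\dots,\sigma_q^2)$, such that for $0<\eta\le\eta_0$ the estimator \eqref{eq:new} is unbiased and equivariant, and
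\[
\calR(\tilde\beta)\le\calR(\hat\beta)-\kappa\eta\,\frac{\sigma_{\min}^4}{\sigma_{\max}^2}<\infty
\]
for all $\beta\in\bbR^p$ and $\sigma_1^2,\dots,\sigma_q^2>0$.
\end{theorem}

Specializing to a common mean resolves the problem described in Section~\ref{sec:intro}.

\begin{theorem}[Inadmissibility of the Graybill--Deal estimator]\label{thm:GD}
For all $q\ge2$ and $n_1,\dots,n_q\ge2$, some unbiased equivariant estimator has strictly smaller variance than $\hat\mu_{\rm GD}$ at every parameter value.
If $n_1,n_2\ge3$, one may take
\begin{equation}\label{eq:newGD}
\tilde\mu=\hat\mu_{\rm GD}+\frac{\eta}{\sum_{j=1}^q1/S_j}\cdot
\frac{S_1^{\ell+1/2}-S_2^{\ell+1/2}}{(S_1+S_2)^{\ell+1}}\;
\psi\bigg((\bar y_1-\bar y_2)\sqrt{\frac{2\ell+3}{S_1+S_2}}\bigg),
\end{equation}
where $S_j=s_j^2/n_j$, $\ell=4\max(n_1,n_2)$, and $0<\eta\le\eta_0(n_1,\dots,n_q)$.
\end{theorem}

Theorem~\ref{thm:GD} does not conflict with the admissibility results in \citep{SM82,DRS21}.
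The estimator \eqref{eq:newGD} is nonlinear in the sample means and so lies outside the classes considered there.

\subsection{Sharpness of the results}

Condition (A2) cannot be weakened if the competing estimators are to be unbiased.

\begin{theorem}[Characterization]\label{thm:iff}
Under (A1), the estimator $\hat\beta$ is admissible among unbiased estimators if and only if $\sum_jp_j=p$.
In that case it coincides with the ordinary least squares estimator.
\end{theorem}

The gain in Theorem~\ref{thm:main} becomes small relative to $\sigma_{\min}^2$ when the variances are very different.
The next result shows that this decay is unavoidable in general.

\begin{theorem}[Order of the gain]\label{thm:order}
In the common mean model with $q=2$, $Q=1$ and $n_1,n_2\ge6$, every unbiased estimator $\delta$ satisfies
\[
\calR(\delta)\ge\calR(\hat\mu_{\rm GD})-C\,\frac{\sigma_{\min}^4}{\sigma_{\max}^2},
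\]
where $C$ depends only on $(n_1,n_2)$.
\end{theorem}

\section{Discussion}\label{sec:disc}

We have shown that weights computed from the separate residual variances are inadmissible whenever the regressions overlap.
The Graybill--Deal estimator is the simplest instance.
The result is decision-theoretic in nature.
We have not optimized the constants, the gain that our proof guarantees is very small, and we do not claim that \eqref{eq:new} is itself admissible.
We therefore do not propose it for routine use.

Three questions seem worth further study.
The first is the size of the largest uniform improvement, and whether an admissible estimator with a simple form dominates \eqref{eq:GD}.
The second concerns weights computed from the residuals of a pooled fit \citep{FR78}.
These weights depend on $Z$, so our argument does not apply to them.
The third is the case of an unknown Cholesky factor, which includes seemingly unrelated regressions \citep{Z62} and the multivariate common mean \citep{CC85}.
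There the estimated off-diagonal entries add terms to the risk that we have not been able to control.

\appendix
\section{Supplementary material: proofs}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$ that may depend on the designs, $Q$, $\ell$ and the $c_j,u_j,v_j$, but not on the unknown parameters or on the number $\lambda$ introduced below.
We write $\bbE(X;A)$ for $\bbE\{XI(A)\}$.
For a random vector $g\in\bbR^r$, let
\[
\calC(g)=\frac1\tau\,\bbE\Big(wZ\sum_{j=1}^r\frac{g_j}{G_j}\Big),
\qquad\text{and let}\qquad
V=\bbE\Big(\frac{w}{T^2}\,Z^2e^{-Z^2/(2T)}\Big).
\]

\subsection{Two identities}

\begin{lemma}\label{lem:id}
{\rm(a)} If $Z\sim N(0,\tau)$ and $t>0$, then
\[
\bbE\{Z\psi(Z/\sqrt t)\}=\frac{(2\ell+1)!!\,\tau\,t^{\ell+1}}{(\tau+t)^{\ell+3/2}},
\qquad
\bbE\{Z^2e^{-Z^2/(2t)}\}=\tau\Big(\frac{t}{\tau+t}\Big)^{3/2}.
\]
{\rm(b)} Let $G\sim\chi^2_m/c$, and let $F$ be continuously differentiable on $(0,\infty)$ with $|F(x)|+|xF'(x)|$ bounded by a polynomial. Then
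\[
c\,\bbE\{GF(G)\}=\bbE\{mF(G)+2GF'(G)\}.
\]
\end{lemma}

\begin{proof}
(a) Let $\varphi_t$ be the $N(0,t)$ density. Then
$\psi(z/\sqrt t)=(-1)^{\ell+1}\sqrt{2\pi}\,t^{\ell+1}\varphi_t^{(2\ell+1)}(z)$.
Integration by parts and the relation $\varphi_t*\varphi_\tau=\varphi_{t+\tau}$ give
\[
\bbE\{Z\varphi_t^{(2\ell+1)}(Z)\}=\tau\,\bbE\varphi_t^{(2\ell+2)}(Z)=\tau\varphi_{t+\tau}^{(2\ell+2)}(0)
=\frac{(-1)^{\ell+1}(2\ell+1)!!\,\tau}{\sqrt{2\pi}\,(t+\tau)^{\ell+3/2}} .
\]
This is the first formula. The second is the same computation with $\ell=0$.

(b) Integrate the derivative of $x^{m/2}e^{-cx/2}F(x)$ over $(0,\infty)$. Both boundary terms vanish.
\end{proof}

\subsection{The risk difference}

\begin{lemma}\label{lem:risk}
Under (A1), $\hat\beta$ is unbiased and equivariant and has finite risk.
Under (A1) and (A2), the same is true of $\tilde\beta$, and for each $\theta>0$ there is a constant $C_\theta>0$, free of $\eta$ and of the unknown parameters, such that
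\[
\calR(\tilde\beta)-\calR(\hat\beta)\le2\eta\,\calC(f)+C_\theta\,\eta^2V .
\]
\end{lemma}

\begin{proof}
Stack the designs into a matrix $X$ and the errors into a vector $\epsilon$.
By Cramer's rule and the Cauchy--Binet formula, $\hat\beta-\beta$ is a convex combination of the vectors $X_I^{-1}\epsilon_I$, where $X_I$ runs over the nonsingular submatrices formed by $p$ rows of $X$ \citep{BT90}.
Thus $\|\hat\beta-\beta\|\lesssim\|\epsilon\|$, and $\hat\beta$ has finite risk.
It is unbiased conditionally on the $s_j^2$, and its equivariance is immediate from \eqref{eq:twostep}.

Since $\psi$ is an odd polynomial times $e^{-x^2/2}$, we have $|\psi(x)|\lesssim|x|e^{-x^2/4}$.
Using $h\le1$ and $S_j\le T$ for $j\le r$, we get
\begin{equation}\label{eq:fbound}
\|f^{(j)}\|\lesssim T^{-1}|Z|\,e^{-Z^2/(4T)},\qquad j=0,1,\dots,r .
\end{equation}
For $i\le r$ we have $w\le S_i^2\le S_iT$.
Hence $w/T^2\le1$ and $w/(TG_i)\le\tau_i$, so $V$ and every term of $\calC(f^{(j)})$ are absolutely convergent.

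Put $z=(U^T)^+f$ and $\Delta=wQ^{-1}Mz$, so that $\tilde\beta=\hat\beta+\eta\Delta$.
Since $\|M\|\lesssim w^{-1/2}$, we have $\Delta^TQ\Delta\lesssim w\|f\|^2$.
By \eqref{eq:fbound}, $\bbE(\Delta^TQ\Delta)\le C_\theta V<\infty$.
The vector $\Delta$ is odd in $Z$, which is symmetric and independent of the $S_j$, so $\bbE\Delta=0$.
Under $y_j\mapsto ty_j+X_j\beta_0$, the quantities $Z$, $S_j$, $f$ and $wM$ are multiplied by $t$, $t^2$, $t^{-1}$ and $t^2$.
Hence $\tilde\beta$ is equivariant.

It remains to compute the cross term, which is integrable by the Cauchy--Schwarz inequality.
By \eqref{eq:twostep},
\[
\Delta^TQ(\hat\beta-\beta)=w\,z^TM(\hat\beta-\beta)=w\sum_{j=1}^q\frac{z^TX_j^T\epsilon_j}{s_j^2}.
\]
By \eqref{eq:chol}, its conditional expectation given $(Z,S_1,\dots,S_q)$ is $\tau^{-1}wZ\sum_{j\le r}z^Tu_j/G_j$.
Finally, $z^Tu_j=f_j$ by \eqref{eq:U}, so the expectation is $\calC(f)$.
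\end{proof}

\subsection{A bound uniform in the variances}

The heart of the proof is the following inequality.

\begin{lemma}\label{lem:key}
There is a constant $\theta>0$, free of the unknown parameters, for which the vector $f$ in \eqref{eq:new} satisfies $\calC(f)\le-\theta V/2$.
\end{lemma}

\begin{proof}
The variable $\lambda=\sum_{j>r}1/S_j$ is independent of $(Z,S_1,\dots,S_r)$.
By conditioning, it suffices to treat $\lambda\ge0$ as a fixed number and to obtain constants that do not depend on it.
Replacing $(Z,S_j,\tau_j,\lambda)$ by $(Z/\sqrt\tau,S_j/\tau,\tau_j/\tau,\lambda\tau)$ divides both $\calC(f)$ and $V$ by $\tau$.
We may therefore assume $\tau=1$.

From now on all indices lie in $\{1,\dots,r\}$.
We have $S_j\le G_j$ and $w=(\lambda+\sum_j1/S_j)^{-2}$.
Fix an index $k$ with $\tau_k\ge1/r$, and put
\[
w_*=\Big(\lambda+\sum_{l\ne k}\frac1{S_l}\Big)^{-2}\ge w,\qquad
N=\sum_{i\ne k}\bbE\Big(\frac{w_*}{G_i}\Big),\qquad
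K=\Big(\frac T{1+T}\Big)^{3/2}.
\]
The variable $w_*$ is independent of $G_k$, and $N$ is finite because $w_*\le G_i^2$ for $i\neq k$.
By Lemma~\ref{lem:id}(a), $V=\bbE(wK/T^2)$.
Let $V_k=\bbE(wK/T^2;\,S_k>T/2)$.
Since $m_k\ge1$ and $1/r\le\tau_k\le1$, the density $\pi_k$ of $S_k$ satisfies
\begin{equation}\label{eq:dens}
\pi_k(s)\lesssim s^{-1/2}\qquad\text{for all }s>0 .
\end{equation}

\medskip\noindent
\emph{Step 1: the sign of $\calC(f^{(0)})$.}
Let $R=(1+hT)^{-a-1}$ and $\kappa_0=(2\ell+1)!!\,h^{\ell+1}$.
Lemma~\ref{lem:id}(a) with $t=hT$ gives
\[
\calC(f^{(0)})=\kappa_0\sum_{i\ne j}\bbE\Big\{wRS_j^{\,a}\Big(\frac1{G_j}-\frac1{G_i}\Big)\Big\}
=\kappa_0\sum_{i\ne j}\bbE\{(G_i-G_j)F_{ij}\},
\qquad F_{ij}=\frac{wRS_j^{\,a}}{G_iG_j},
\]
where the sums run over ordered pairs.
Regard $F=F_{ij}$ as a function of $(G_1,\dots,G_r)$, and write $\partial_l=\partial/\partial G_l$.
Since $w\le S_iS_j$, we have $0<F\le G_j^a$.
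For every $l$,
\[
G_l\partial_l\log w=\frac{2\sqrt w}{S_l}\in[0,2],\qquad
G_l\partial_l\log R=-\frac{(a+1)hS_l}{1+hT}\in[-(a+1)hG_l,\,0].
\]
Thus Lemma~\ref{lem:id}(b) applies to $F$ in each variable, and
\[
G_i\partial_iF\le F,\qquad G_j\partial_jF\ge\{a-1-(a+1)hG_j\}F .
\]
The first inequality yields $c_i\bbE(G_iF)\le(m_i+2)\bbE F$.
The second yields
\[
\{c_j+2(a+1)h\}\,\bbE(G_jF)\ge(m_j+2a-2)\,\bbE F\ge2\ell\,\bbE F .
\]
By \eqref{eq:tuning}, $2(a+1)h\le c_j$, and therefore
$\bbE(G_jF)\ge(\ell/c_j)\,\bbE F\ge2\,\bbE(G_iF)$.
It follows that $\bbE\{(G_i-G_j)F\}\le-\bbE(G_jF)/2$.
Keeping only the pairs with $j=k$, we obtain
\begin{equation}\label{eq:step1}
\calC(f^{(0)})\le-\frac{\kappa_0}2\sum_{i\ne k}\bbE\Big(\frac{wRS_k^{\,a}}{G_i}\Big).
\end{equation}

\medskip\noindent
\emph{Step 2: the size of $\calC(f^{(0)})$.}
Let $G_*=1+\sum_{l\ne k}G_l$, and fix $i\ne k$.
On the event $\{1\le G_k\le2\}$ we have $S_k\ge1/r$ and $1+hT\le3G_*$.
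Moreover $w_*^{-1/2}\ge1/S_i\ge1/G_*$, so on the same event
\[
w^{-1/2}=w_*^{-1/2}+1/S_k\le(1+rG_*)\,w_*^{-1/2}.
\]
Write $\Phi(G)=w_*/G_i$ as a function of $G=(G_l)_{l\ne k}$.
Since $G_k$ is independent of $G$,
\[
\bbE\Big(\frac{wRS_k^{\,a}}{G_i}\Big)\gtrsim\bbE\{\Phi(G)\,G_*^{-a-3}\}
\gtrsim\bbE\Big\{\Phi(G)\,e^{-\sum_{l\ne k}c_lG_l/2}\Big\}
=2^{-\sum_{l\ne k}m_l/2}\;\bbE\Phi(G/2).
\]
The last equality is a change of scale in the gamma densities.
Halving $G$ divides $w_*$ by at most $4$, so $\Phi(G/2)\ge\Phi(G)/2$.
Together with \eqref{eq:step1}, this shows that for a constant $\kappa_1>0$,
\begin{equation}\label{eq:step2}
\calC(f^{(0)})\le-\kappa_1N .
\end{equation}

\medskip\noindent
\emph{Step 3: an upper bound on $V$.}
The function $\Phi$ of Step 2 satisfies $\Phi\le G_i$ and $|G_i\partial_i\Phi|\le\Phi$.
Lemma~\ref{lem:id}(b) then gives $\bbE w_*=\bbE(G_i\Phi)\lesssim N$.
Let $T_*=T-S_k$.
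We have $K/T^2\le T^{-1/2}$, and the event $\{S_k\le T/2\}$ equals $\{S_k\le T_*\}$.
Conditioning on $G$ and using \eqref{eq:dens},
\[
V-V_k\le\bbE\big(w_*T_*^{-1/2};\,S_k\le T_*\big)\lesssim\bbE w_*\lesssim N .
\]
If $m_k\ge2$, then $\bbE G_k^{-1/2}<\infty$, and so
$V_k\le\bbE(w_*)\,\bbE(S_k^{-1/2})\lesssim N$.
In all cases, for a constant $C_1$,
\begin{equation}\label{eq:step3}
V\le C_1N+V_k\,I(k\in\calJ).
\end{equation}

\medskip\noindent
\emph{Step 4: the terms with one degree of freedom.}
Let $j\in\calJ$. By \eqref{eq:fj} and Lemma~\ref{lem:id}(a),
\begin{equation}\label{eq:Cfj}
\calC(f^{(j)})=\sum_{i\ne j}B_{ij}-(r-1)B_{jj},\qquad
B_{ij}=\bbE\Big(\frac{wK}{TG_i};\,S_j>T/2\Big)\ge0 .
\end{equation}
If $j=k$, then $1/G_k=\tau_k/S_k\ge1/(rT)$ shows that $(r-1)B_{kk}\ge V_k/2$.

We claim that $B_{ij}\lesssim N$ for all $i\ne j$.
For $i\ne k$ this follows from $w\le w_*$ and $K/T\le1$.
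Now let $i=k$, so that $j\ne k$, and define
\[
\omega(s)=\Big(\lambda+\sum_{l\ne j,k}\frac1{S_l}+\frac1s\Big)^{-2}.
\]
This random function is independent of $(G_j,G_k)$.
It satisfies $w\le\omega(S_k)$ and $\omega(S_j)=w_*$.
On $\{S_j>T/2\}$ we have $S_k<S_j$ and $K/T\le(2S_j)^{1/2}$.
Using $1/G_k\le1/S_k$ and \eqref{eq:dens}, and then substituting $s=\tau_jx$, we find
\[
B_{kj}\lesssim\bbE\Big\{S_j^{1/2}\int_0^{S_j}\omega(s)s^{-3/2}ds\Big\}
=\int_0^\infty\bbE\{\omega(\tau_jx)\}\,x^{-3/2}\,\bbE(G_j^{1/2};\,G_j>x)\,dx .
\]
Because $m_j=1$, the density $\gamma$ of $G_j$ is proportional to $x^{-1/2}e^{-c_jx/2}$.
Hence $\bbE(G_j^{1/2};G_j>x)=(2/c_j)\,x^{1/2}\gamma(x)$.
The last integral is therefore $(2/c_j)\,\bbE(w_*/G_j)\lesssim N$, which proves the claim.

Summing \eqref{eq:Cfj} over $\calJ$, and enlarging $C_1$ if necessary, we get
\begin{equation}\label{eq:step4}
\sum_{j\in\calJ}\calC(f^{(j)})\le C_1N-\frac12V_k\,I(k\in\calJ).
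\end{equation}

\medskip\noindent
\emph{Step 5: conclusion.}
There are finitely many choices of $k$, so we may take the same $\kappa_1$ and $C_1>0$ for all of them.
Let $\theta=\kappa_1/(2C_1)$.
By \eqref{eq:step2}, \eqref{eq:step4} and \eqref{eq:step3},
\[
\calC(f)\le-\theta C_1N-\frac\theta2V_k\,I(k\in\calJ)\le-\frac\theta2V . \qedhere
\]
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\theta$ from Lemma~\ref{lem:key}, and let $\eta_0=\theta/(2C_\theta)$.
For $0<\eta\le\eta_0$, Lemmas~\ref{lem:risk} and \ref{lem:key} give
\[
\calR(\tilde\beta)-\calR(\hat\beta)\le-\eta(\theta-C_\theta\eta)V\le-\eta\theta V/2 .
\]
By Lemma~\ref{lem:id}(a), $V=\bbE\{w\,\tau\,T^{-1/2}(\tau+T)^{-3/2}\}$.
The event that $1\le G_j\le2$ for all $j\le q$ has a positive probability that does not depend on the parameters.
On this event, $\tau\le T\le2\tau$ and $w\ge(\sum_{j\le q}1/\tau_j)^{-2}$.
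Thus
\[
V\gtrsim\frac1\tau\Big(\sum_{j=1}^q\frac1{\tau_j}\Big)^{-2}\gtrsim\frac{\sigma_{\min}^4}{\sigma_{\max}^2}.
\]
The remaining assertions are part of Lemma~\ref{lem:risk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GD}]
Apply Theorem~\ref{thm:main} with $p=1$, $Q=1$, $c_j=m_j=n_j-1$, $r=2$, $(u_1,u_2)=(1,-1)$, and $v_j=1/n_j$ for all $j$.
This proves the first assertion.
Here $Z=\bar y_1-\bar y_2$, $wM=(\sum_j1/S_j)^{-1}$ and $(U^T)^+f=f_1$.
If $n_1,n_2\ge3$, then $\calJ$ is empty and $2(m_i+2)m_j/m_i\le4m_j$ for $i,j\le2$.
So $\ell=4\max(n_1,n_2)$ satisfies \eqref{eq:tuning} with $h=1/(2\ell+3)$, and \eqref{eq:new} reduces to \eqref{eq:newGD}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
Under (A1) we have $\sum_jp_j\ge p$, and Theorem~\ref{thm:main} covers the case of strict inequality.
Suppose that $\sum_jp_j=p$.
Then $\beta\mapsto(X_1\beta,\dots,X_q\beta)$ is a bijection from $\bbR^p$ onto the product of the column spaces.
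For any positive weights, the weighted least squares estimator is therefore the unique solution of $X_j\hat\beta=X_j\hat b_j$, $j=1,\dots,q$.
In particular, it is the ordinary least squares estimator.
The model is now a product of $q$ Gaussian linear models with unrelated parameters, so $(X_j\hat b_j,s_j^2)_{j\le q}$ is complete and sufficient.
By the Lehmann--Scheff\'e theorem, $\hat\beta$ has uniformly minimum risk among unbiased estimators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Use the notation of the proof of Theorem~\ref{thm:GD}, and fix the variances.
In the submodel where only $\mu$ is unknown, $\mu^*=(\tau_2\bar y_1+\tau_1\bar y_2)/\tau$ is unbiased, complete and sufficient.
Hence $\calR(\delta)\ge\calR(\mu^*)$.
The variable $\mu^*$ is independent of $(Z,S_1,S_2)$, and
\[
\hat\mu_{\rm GD}-\mu^*=\Big(\frac{S_2}T-\frac{\tau_2}\tau\Big)Z=\frac{\tau_1\tau_2(G_2-G_1)}{\tau T}\,Z .
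\]
Since $T\ge\tau\min(G_1,G_2)$, it follows that
\[
\calR(\hat\mu_{\rm GD})-\calR(\mu^*)\le\frac{\tau_1^2\tau_2^2}{\tau^3}\,
\bbE\Big(\frac{G_1^2}{G_2^2}+\frac{G_2^2}{G_1^2}\Big).
\]
The expectation is finite because $m_1,m_2\ge5$, and $\tau_1^2\tau_2^2/\tau^3\lesssim\sigma_{\min}^4/\sigma_{\max}^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW69} Bement, T.~R. and Williams, J.~S. (1969). Variance of weighted regression estimators when sampling errors are independent and heteroscedastic. \emph{J. Amer. Statist. Assoc.} 64, 1369--1382.

\bibitem{BT90} Ben-Tal, A. and Teboulle, M. (1990). A geometric property of the least squares solution of linear equations. \emph{Linear Algebra Appl.} 139, 165--170.

\bibitem{B79} Brown, L.~D. (1979). A heuristic method for determining admissibility of estimators---with applications. \emph{Ann. Statist.} 7, 960--994.

\bibitem{BC74} Brown, L.~D. and Cohen, A. (1974). Point and confidence estimation of a common mean and recovery of interblock information. \emph{Ann. Statist.} 2, 963--976.

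\bibitem{CL25} Cao, X. and Lee, K. (2025). Scalable Bayesian inference on high-dimensional multivariate linear regression. arXiv:2508.16446.

\bibitem{CC85} Chiou, W.-J. and Cohen, A. (1985). On estimating a common multivariate normal mean vector. \emph{Ann. Inst. Statist. Math.} 37, 499--506.

\bibitem{DRS21} Duanmu, H., Roy, D.~M. and Schrittesser, D. (2021). Admissibility is Bayes optimality with infinitesimals. arXiv:2112.14257.

\bibitem{EM76} Efron, B. and Morris, C. (1976). Families of minimax estimators of the mean of a multivariate normal distribution. \emph{Ann. Statist.} 4, 11--21.

\bibitem{EP92} Elfessi, A. and Pal, N. (1992). A note on the common mean of two normal populations with order restricted variances. \emph{Comm. Statist. Theory Methods} 21, 3177--3184.

\bibitem{FR78} Fuller, W.~A. and Rao, J.~N.~K. (1978). Estimation for a linear regression model with unknown diagonal covariance matrix. \emph{Ann. Statist.} 6, 1149--1158.

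\bibitem{GD59} Graybill, F.~A. and Deal, R.~B. (1959). Combining unbiased estimators. \emph{Biometrics} 15, 543--550.

\bibitem{HKS08} Hartung, J., Knapp, G. and Sinha, B.~K. (2008). \emph{Statistical Meta-Analysis with Applications}. Wiley.

\bibitem{KS74} Khatri, C.~G. and Shah, K.~R. (1974). Estimation of location parameters from two linear models under normality. \emph{Comm. Statist.} 3, 647--663.

\bibitem{K87} Kubokawa, T. (1987). Admissible minimax estimation of a common mean of two normal populations. \emph{Ann. Statist.} 15, 1245--1256.

\bibitem{NH77} Norwood, T.~E. and Hinkelmann, K. (1977). Estimating the common mean of several normal populations. \emph{Ann. Statist.} 5, 1047--1050.

\bibitem{PLCK07} Pal, N., Lin, J.-J., Chang, C.-H. and Kumar, S. (2007). A revisit to the common mean problem: comparing the maximum likelihood estimator with the Graybill--Deal estimator. \emph{Comput. Statist. Data Anal.} 51, 5673--5681.

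\bibitem{SM82} Sinha, B.~K. and Mouqadem, O. (1982). Estimation of the common mean of two univariate normal populations. \emph{Comm. Statist. Theory Methods} 11, 1603--1614.

\bibitem{S64} Stein, C. (1964). Inadmissibility of the usual estimator for the variance of a normal distribution with unknown mean. \emph{Ann. Inst. Statist. Math.} 16, 155--160.

\bibitem{S81} Stein, C. (1981). Estimation of the mean of a multivariate normal distribution. \emph{Ann. Statist.} 9, 1135--1151.

\bibitem{Z70} Zacks, S. (1970). Bayes and fiducial equivariant estimators of the common mean of two normal distributions. \emph{Ann. Math. Statist.} 41, 59--69.

\bibitem{Z62} Zellner, A. (1962). An efficient method of estimating seemingly unrelated regressions and tests for aggregation bias. \emph{J. Amer. Statist. Assoc.} 57, 348--368.

\end{thebibliography}

\end{document}
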